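\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\title{Quasisymmetric triangulation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This article concerns polyhedra which are topological manifolds. We show that all their singularities can be removed by a quasisymmetric change of coordinates. For spheres the result is the following.

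\begin{theorem}\label{thm:sphere}
Let $n\ne4$, and let $P$ be a finite polyhedron homeomorphic to $\bS^n$. Then there exists a quasisymmetric homeomorphism $P\to\bS^n$.
\end{theorem}

A finite polyhedron carries the metric of a PL embedding in a Euclidean space; any two such metrics are bilipschitz equivalent. An embedding $f$ between metric spaces is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$,
\[
|x-a|\le t|x-b|\quad\text{implies}\quad|f(x)-f(a)|\le\eta(t)|f(x)-f(b)|.
\]

The difficulty comes from non-combinatorial triangulations. By the work of Edwards \cite{Ed} and Cannon \cite{Ca}, the $j$-fold suspension of a homology sphere $H$ is a topological sphere for $j\ge2$. Siebenmann and Sullivan \cite{SS} noticed that, if $\pi_1H\ne1$, a homeomorphism onto $\bS^n$ must spread the suspension sphere over a set of Hausdorff dimension at least $n-2$. Hence it cannot be Lipschitz, and they asked whether it can be quasisymmetric. For double suspensions of homology $3$-spheres this is Question~12 of Heinonen and Semmes \cite{HS}; see also \cite{He2,DPT}. Pankka and Wu \cite{PW} recall the question when they construct a metric $4$-sphere which has a BLD map, but no bilipschitz map, onto $\bS^4$. They regard it as out of reach.

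The closest published results point in both directions. Sullivan \cite{Su} proved that quasiconformal structures are unique for $n\ne4$, but this presupposes charts. Semmes \cite{Se}, Heinonen and Wu \cite{HW}, and Pankka and Wu \cite{PW2} found geometrically good manifolds, some singular only along a line, which have no quasisymmetric charts. We prove that polyhedra always have them. The full statement is as follows.

\begin{theorem}[Quasisymmetric triangulation theorem]\label{thm:main}
Let $P$ be a finite polyhedron which is a closed topological $n$-manifold.
\begin{enumerate}
\item Every point of $P$ has a neighborhood which embeds quasisymmetrically in $\R^n$.
\item If $n\ne4$, then $P$ is quasisymmetrically equivalent to every finite polyhedron and every Riemannian manifold homeomorphic to it.
\end{enumerate}
\end{theorem}

Part (2) is false for $n=4$ by Donaldson and Sullivan \cite{DS}. We do not know whether Theorem~\ref{thm:sphere} holds for $n=4$.

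\begin{remark}
The singular set of $P$ may have any dimension up to $n-4$, and its links may themselves be singular. This general case cannot be reached from double suspensions by taking products, since $\id\times f$ is not quasisymmetric unless $f$ is locally bilipschitz. A singular line can be reparametrized at will. A stratum of dimension $k\ge2$ has a conformal structure, which must survive while the stratum is spread over a set of dimension at least $n-2$.
\end{remark}

\subsection{Applications}
Heinonen \cite[Problem 2]{He2} asked which topological dimensions occur for branch sets of quasiregular maps. Topological branched covers which branch in codimension four are known from the double suspension theorem \cite{CT}. We obtain quasiregular ones in every dimension $n\ge5$.

\begin{theorem}[Small branch sets]\label{thm:branch}
For each $n\ge5$ there exists a quasiregular map $\bS^n\to\bS^n$ of degree $120$ whose branch set is a round $(n-4)$-sphere.
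\end{theorem}

This is an instance of a general fact.

\begin{theorem}[Quasiregular models]\label{thm:models}
Let $n\ge5$, and let $f\colon P\to P'$ be a discrete and open simplicial map between finite polyhedra homeomorphic to $\bS^n$. Then there are homeomorphisms $\varphi\colon P\to\bS^n$ and $\varphi'\colon P'\to\bS^n$ for which $\varphi'f\varphi^{-1}$ is quasiregular.
\end{theorem}

\subsection{Outline of the proof}
Near a $k$-simplex, $P$ is the product of $\R^k$ and a cone. The chart is a limit of nested tubes $\R^k\times C$, where $C$ is a contractible manifold. The task is to place inside any tube a finer one whose distortion has a \emph{universal} bound.

In Part~\ref{part:evolution} we remove a net of small balls from $\R^k$. What is left of the tube is tame, so it can be made thin and, by the twists of Nash \cite{Na}, nearly conformal. Each removed ball hangs from the rest by a \emph{thread} $I\times Z$, where $I$ is an interval and $Z$ is contractible. The threads carry all the wildness. The stratum passes through a thread as a cylinder $I\times\bS^{k-1}$, so threads can be lengthened at no conformal cost. Tunnels play a similar role in \cite{PW}.

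In Part~\ref{part:knitting} we remove the distortion of a thread by stretching the target in one direction at a time. For this the thread must be made periodic across a hyperplane. That is the subject of Part~\ref{part:periodicity}. It adapts handle trading and Stallings' method of embedding up to homotopy \cite{St2}, with acyclic replacements in the spirit of Hausmann and Vogel \cite{HV}. Dimension five needs a separate argument.

\part{Preliminaries}

\section{Preliminaries on manifolds}

Manifolds are topological unless stated otherwise. We write $cL$ for the open cone over $L$, $r=|y|$ for its radial coordinate, and $\bar cL$ for $\{r\le1\}$. We use the following results.

\begin{enumerate}
\item[(T1)] \cite{EK} Let $K$ be a compact and $D$ a closed set in a manifold. An embedding $g$ of a fixed neighborhood of $K$, which is close to the inclusion and equals it on a fixed neighborhood of $D$, agrees on $K$ with a homeomorphism $\theta_g$ which is the identity on $D$ and off a fixed compact set. The map $g\mapsto\theta_g$ is continuous and takes the inclusion to the identity.
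\item[(T2)] \cite{KS,Qu1} Two collared, equally oriented embeddings of the $n$-ball in the interior of a connected $n$-manifold differ by a compactly supported isotopy.
\item[(T3)] \cite{Ke,KS,FQ,Ca} A closed manifold $H$ with the homology of $\bS^{m-1}$, $m\ge4$, bounds a compact contractible manifold $C$. The double of $C$ is a sphere, and $C\times[0,1]^j$ is a ball for $j\ge1$. The space $\R\times cH$ is a manifold.
\item[(T4)] \cite{Qu1,Qu2,Si2} A closed polyhedral homology manifold is the cell-like image of a manifold of the same dimension. A proper cell-like map between $n$-manifolds without boundary, $n\ge5$, can be finely approximated by homeomorphisms.
\item[(T5)] \cite{KS,FQ} Transversality and general position hold for topological manifolds. A manifold of dimension at least $6$ with smooth interior has a PL structure. In dimensions $n\ge5$, smooth structures are classified up to isotopy, also relatively, by maps into the $2$-connected space $\mathrm{TOP}/\mathrm O$.
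\item[(T6)] \cite{Su,TV2} For $n\ne4$, a homeomorphism between quasiconformal $n$-manifolds can be finely approximated by locally quasiconformal ones, without change on a closed set near which it is already locally quasiconformal.
\end{enumerate}

\begin{lemma}\label{lem:dilation}
If $cL$ is an $n$-manifold, $n\ge5$, then some homeomorphism $cL\to\R^n$ conjugates a dilation $\delta$ of the cone to $x\mapsto x/2$.
\end{lemma}
\begin{proof}
Let $\varphi\colon B\to\bar B^n$ parametrize a collared ball about the vertex, and choose $\delta$ with $\delta B\subset\inte B$. By (T2) we may change $\varphi$ inside $B$ so that $\varphi\delta=\varphi/2$ on $\partial B$. Extend $\varphi|B\setminus\inte\delta B$ equivariantly.
\end{proof}

\section{Preliminaries on solid families}

Following Tukia and V\"ais\"al\"a \cite{TV2}, we call a family of maps between $n$-manifolds \emph{solid} if, near each point, its members are embeddings and form a relatively compact set in the space of embeddings. A limit of injective members is then injective. The family is \emph{$C^1$-solid} if the derivatives also form a relatively compact set of continuous maps into $GL_n$. The words \emph{modulo similarities} allow each member to be followed by a similarity of $\R^n$.

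\begin{lemma}\label{lem:finite}
Let $\cF$ be a solid family of maps $O\to\R^n$ with only finitely many restrictions to some neighborhood of a closed set $D$. Let $K\subset O$ be compact. Then there is a solid family of homeomorphisms $\theta_g$, $g\in\cF$, for which there are only finitely many maps $g\theta_g|K$. They are arbitrarily close to the identity, and equal to it on $D$ and off a fixed compact set.
\end{lemma}
\begin{proof}
For each restriction near $D$ choose finitely many members $g_0$ which are sufficiently dense. Apply (T1) to the branch of $g^{-1}g_0$ close to the inclusion.
\end{proof}

Consider now pairs $K_i\subset O_i$ of compact and open sets, all identified with one model pair. We assume that each $O_i$ meets a bounded number of the others and that finitely many transition maps occur. The \emph{shapes} of a map $g$ are the maps $g|O_i$, read in the model. There are two examples:
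\begin{enumerate}
\item[(a)] $K_i=[i,i+1]\times K$ and $O_i=(i-\frac14,i+\frac54)\times V$, where $V$ is an open cone or the interior of a compact contractible manifold;
\item[(b)] $K_i=Q_i\times L\subset\R^k\times cL$, where $Q_i$ are dyadic Whitney cubes of $\R^k\times(0,\infty)$, and $O_i$ is slightly larger.
\end{enumerate}
The next lemma is a form of the finiteness argument in \cite{TV2}.

\begin{lemma}[Patching]\label{lem:patch}
Let $n\ge5$, and let the shapes of $g$ belong to a solid family $\cF$ modulo similarities. Then there is a homeomorphism $\theta$ for which $g\theta$ has, modulo similarities, finitely many shapes on a fixed neighborhood of the sets $K_i$. It is a composition of a bounded number of homeomorphisms, each supported in disjoint sets $O_i$ and solid there. The shapes and the bounds depend only on $\cF$. We may also arrange any one of the following.
\begin{enumerate}
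\item If the shapes lie in $\cF$ modulo translations, then finiteness holds modulo $\Z^n$, and $\theta$ is arbitrarily close to the identity.
\item In case \textup{(a)}, if $V$ is a smooth manifold, then $g\theta$ is a local diffeomorphism near the sets $K_i$.
\item In case \textup{(b)}, if the sets $O_i$ have quasisymmetric charts, then $g\theta$ is locally quasisymmetric near the sets $K_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize each shape by a map $x\mapsto2^ax+b$, where $a\in\Z$ and $b\in\Z^n$; take $a=0$ for (1). The normalizations of overlapping shapes differ by one of finitely many maps. Color the indices so that sets $O_i$ of equal color are disjoint, and treat one color at a time. At each stage there are finitely many shapes near the sets already treated. So Lemma~\ref{lem:finite} applies, after these neighborhoods are slightly decreased.

After each stage we may modify each of the finitely many new shapes by a compactly supported homeomorphism which is fixed near the earlier sets. For (3) we use (T6) and (T1). For (2) we enlarge $K$ to a contractible set and color by parity. The smoothing problem is then posed on a contractible manifold, or on a pair homotopy equivalent to $([0,1],\{0,1\})$. It has a solution by (T5).
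\end{proof}

If the shapes in (2) are already $C^1$-solid over the first and the last interval, then finiteness is obtained there by a $C^1$-small perturbation. Thus (2) holds relative to such ends.

\part{Periodicity}\label{part:periodicity}

\section{Statement of the Periodicity theorem}

In this part and the next, $n\ge5$, $H$ is a homology $(n-2)$-sphere, and $X=\R\times cH$, with points $(t,y)$. The line $y=0$ is the \emph{axis}, and $T_r=\{|y|<r\}$.

Let $S\subset\R^{n-1}$ be a compact connected smooth $(n-1)$-manifold. For each integer $N\ge2$, let $\psi_N$ be a homeomorphism of $\R^n$ acting on the coordinate $x_1$ alone, equal to the identity for $x_1\le0$ and to the translation by $N-1$ for $x_1\ge1$.

\begin{theorem}[Periodicity theorem]\label{thm:periodic}
Let $g$ embed an open subset of $X$ in $\R^n$. Suppose that its image contains the slab $[0,1]\times S$, and that the side $[0,1]\times\partial S$ misses the image of the axis. Then there are $\varepsilon>0$, homeomorphisms $\theta_N$ supported in the preimage of the slab, and increasing $1$-Lipschitz homeomorphisms $u_N$ of $\R$ with the following property. The restrictions of the maps
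\[
\psi_N\circ g\circ\theta_N\circ(u_N\times\id),\qquad N\ge2,
\]
to the $\varepsilon$-balls about the points of the axis sent to $[0,N]\times S$ form a solid family modulo translations. Outside the slab, $u_N^{-1}$ is locally a translation.
\end{theorem}

We identify $W=(0,1)\times S$ with its preimage in $X$, and write $\pi=\pi_1S$. Homology has coefficients in $\Z\pi$ unless stated otherwise. Let $J$ be the part of the axis in $W$. Fix a thin closed neighborhood $\nu=J\times\bar cH$ of $J$ in $W$, of variable radius. For $A\subset W$ put $A^\circ=A\setminus\inte\nu$.

\section{Cuts and trading}

A \emph{cut} is a compact bicollared set $\Sigma$ which splits $W$ into a lower side $A$ and an upper side $A^+$. We require that $\Sigma^\circ$ be a manifold, that $\Sigma\cap\nu$ consist of finitely many fibers $\{t\}\times\bar cH$, and that $\Sigma$ be a level set of $x_1$ near the side of $W$. In $\nu$ and near the side, the bicollar is the obvious one. Cuts exist below any level: approximate $x_1$ by a function which is a PL function of $t$ near $\nu$, and use transversality.

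A \emph{bead} is a set $I\times\bar cH$, where $I\subset J$ is a compact interval. Let $U$ be a side of $\Sigma$. A \emph{complex over $U$} is a finite relative CW complex $(P,\Sigma)$ with a map $f\colon P\to U$ extending the inclusion. It is \emph{clean} if it is built from $\Sigma$ and finitely many disjoint beads in $U\setminus\Sigma$ by attaching cells whose closures are mapped into $U^\circ$. Then $P^\circ$ has the evident meaning. An \emph{equivalence} is a homotopy equivalence which commutes with the maps to $U$ up to homotopy.

\begin{lemma}[Cleaning]\label{lem:clean}
Let $K$ be clean, and let $P$ be a complex over $U$ obtained from $K$ by attaching cells of dimension at most $d$, where $1\le d\le n-2$. Then $P$ is equivalent, relative to $K$, to a clean complex obtained from $K$ by adding beads and cells of dimension at most $d$.
\end{lemma}
\begin{proof}
Let first $d\le2$. Since $H$ is connected, we can move the new $1$-skeleton and the attaching maps off $\inte\nu$. After a homotopy, each $2$-cell meets $\nu$ in finitely many discs, each mapped to its own fiber. Replace these discs by beads.

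Let now $d\ge3$. Up to homotopy, $P$ is a polyhedron and $P=P_{\rm out}\cup P_{\rm in}$, where the subpolyhedra $P_{\rm out}\supset K^\circ$ and $P_{\rm in}$ are mapped into $U^\circ$ and $\nu$, respectively. On $P_{\rm in}$ write $f=(t,y)$. Form $\widehat P$ as follows. Glue $P_{\rm in}\times H$ to $P_{\rm out}$ along the graph of $y\colon P_{\rm in}\cap P_{\rm out}\to H$. Restore the cones and beads of $K$. In each component of $P_{\rm in}$ containing none of these, choose a point $x$ and attach a cone to $\{x\}\times H$.

Map $P_{\rm in}\times H$ to $U^\circ$ by $(x,z)\mapsto(t(x),z)$. After we slide the new cones to free positions and thicken them to beads, $\widehat P$ is clean. Since the fibers of $\nu$ are contractible, the projection $\widehat P\to P$ commutes with the maps to $U$ up to homotopy relative to $K$.

Over $P_{\rm in}$, the projection is equivalent to the inclusion
\[
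(P_{\rm in}\times H)\cup(F\times\bar cH)\subset P_{\rm in}\times\bar cH,
\]
where $F$ is a finite set meeting every component. This is an isomorphism on fundamental groups. On universal covers the relative homology is $H_*(\widetilde P_{\rm in},\widetilde F;\Z)\otimes H_*(\bar cH,H;\Z)$. It vanishes below degree $n$, because $H$ is a homology sphere. Hence $\widehat P\to P$ is $(n-1)$-connected.

It remains to lower the dimension; we work in each component. Let $P_1\subset\widehat P$ consist of $K$, the beads, and the cells of dimension less than $d$. The map $P_1\to P$ is $(d-1)$-connected, and its relative cohomology vanishes above degree $d$ for all coefficients. Thus $H_d(P,P_1;\Z\pi_1P)$ is its only nonzero homology module, and it is stably free \cite{Wa}. Make it free by adding trivially mapped $(d-1)$-spheres to $P_1$. It is generated by the $d$-cells of $\widehat P$ and the null-homotopies of these spheres. Since $\pi_1P_1^\circ\to\pi_1P$ is onto, a basis is represented by $d$-discs in $\widehat P^\circ$ with boundary in $P_1^\circ$. Attach these discs to $P_1$.
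\end{proof}

\begin{lemma}[Trading]\label{lem:trade}
Let $f\colon P\to U$ be a complex over $U$ of relative dimension $d\le n-3$. If $d\ge3$, assume that $f$ is $(d-2)$-connected. Then there is a cut $\Sigma'\subset U$ for which the region $N$ between $\Sigma$ and $\Sigma'$ is equivalent to $P$. The pair $(N^\circ,\Sigma'^\circ)$ is $2$-connected, and up to homotopy $N$ is $\Sigma'\cup N^\circ$ with $n$-cells attached. If $P$ is clean and $d\le2$, then also $N^\circ\simeq P^\circ$ over $U^\circ$.
\end{lemma}
\begin{proof}
Let $n\ge6$, and give $U^\circ$ a PL structure. We replace $P$ by an embedded clean complex. Suppose that $P$ is obtained from an embedded clean complex $K$, with cells of dimension at most $n-3$, by attaching cells of dimension at most $d$. Initially $K=\Sigma$. By Lemma~\ref{lem:clean} we may take $P$ clean. In general position the singular set of $f$ has dimension at most $d-3$. So $f$ is an embedding if $d\le2$.

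If $d\ge3$, then up to homotopy $f(P)$ is $P$ with cells of dimension at most $d-2$ attached. As $f$ is $(d-2)$-connected, it retracts to $P$ over $U$. Hence $P$ is equivalent to $f(P)$ with cells of dimension at most $d-1$ attached. Repeat with $K=f(P)$.

Now let $N$ be the union of $\Sigma$, the beads, and a regular neighborhood of the cells, thickened by a collar. The cells have codimension at least three, so $(N^\circ,\Sigma'^\circ)$ is $2$-connected. Each bead is a cone over its boundary, which is a homotopy $(n-1)$-sphere in $\Sigma'\cup N^\circ$.

If $n=5$, then $d\le2$. By topological general position we embed the cells of a clean complex one at a time as cores of handles, with the same conclusion.
\end{proof}

We refer to the passage from $\Sigma$ to $\Sigma'$ as \emph{trading $P$}. Each side of a cut is equivalent to a finite complex. After trading its $2$-skeleton, the new cut has the same fundamental groupoid as the remainder of that side. By van Kampen's theorem, the opposite side then has the fundamental groupoid of $W$. A second trade, in the opposite side, gives a connected cut with $\pi_1\Sigma\cong\pi$. We call such a cut \emph{good}.

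Both sides of a good cut have fundamental group $\pi$, and their inclusions in $W$ have homotopy sections. By excision, $(A,\Sigma)$ and $(A^+,\Sigma)$ are therefore $2$-connected. For a low level $S_0\subset A$, excision and duality give
\begin{equation}\label{eq:duality}
H_i(A,S_0)\cong H_{i+1}(A^+,\Sigma),\qquad H^i(A,S_0)\cong H_{n-i}(A,\Sigma)
\end{equation}
with arbitrary $\Z\pi$-module coefficients.

\section{A self-embedding}

\begin{proposition}\label{prop:self}
There are a good cut $\Sigma$ and an embedding $E\colon A\to A\setminus\Sigma$, with $E\Sigma$ bicollared, which is the identity below a level $S_0$ and induces zero on $H_*(A,S_0)$. Near the side, $E$ acts on $x_1$ alone. On $A\cap\nu$ it has the form $v\times\id$, where $v$ is PL and $1$-Lipschitz.
\end{proposition}
\begin{proof}
Start with a good cut. For $n\ge6$, trade the $(n-3)$-skeleton of $A$. Then $(A,\Sigma)$ is $(n-3)$-connected; for $n=5$ this is automatic. By \eqref{eq:duality}, $G=H_2(A,S_0)$ is the only nonzero homology module of $(A,S_0)$, and it is stably free. Hence $A^+$ is equivalent to a complex of relative dimension three \cite{Wa}.

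If $n\ge6$, we trade this complex. Then $H_*(A,S_0)=0$, and we let $E$ be a push along the collar of $\Sigma$. For the rest of the proof, $n=5$.

\step{Step 1: Spheres.}
Take a clean $3$-complex equivalent to $A^+$, and trade its $2$-skeleton. The new module $G$ is generated by the attaching spheres of the $3$-cells. They lie in $N^\circ$, so they can be moved into the new $\Sigma^\circ$.

Thus every element of $G$ is represented by a sphere in $\Sigma^\circ$. This property survives the trade of a $2$-complex in $A$ which produces a good cut $\Sigma'$. Indeed, the old spheres can be moved through $N^\circ$ into $\Sigma'^\circ$. The new classes are boundaries of elements of $H_3(N,\Sigma')$, and these come from $\pi_3(N^\circ,\Sigma'^\circ)$ by the Hurewicz theorem.

\step{Step 2: Dual discs.}
By \eqref{eq:duality}, $A$ is also equivalent to a clean $3$-complex $P$. Choose a cut below the image of $P$, and trade the $2$-skeleton of its lower side. The compact region $Y$ between the resulting cut and $\Sigma$ has fundamental group $\pi$. We lower $S_0$ so that it lies below $Y$.

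The finitely generated group $\pi_1Y^\circ$ is generated by the image of $\pi_1\Sigma^\circ$ and finitely many conjugates of copies of $\pi_1H$. Add to $P$ one bead and one connecting arc for each conjugate. Then $\pi_1P^\circ\to\pi_1Y^\circ$ is onto. Trade the $2$-skeleton of $P$, and keep the notation $\Sigma,A,Y,G$ for the new objects. Now $\pi_1\Sigma^\circ\to\pi_1Y^\circ$ is onto.

The $3$-cells of $P$ give a basis of $H_3(A,\Sigma)\cong G^*$. The pairs $(Y^\circ,\Sigma^\circ)$ and $(N^\circ,\Sigma^\circ)$ are $1$- and $2$-connected. By homotopy excision, the basis is therefore represented by maps $\Delta_i\colon(D^3,\bS^2)\to(Y^\circ,\Sigma^\circ)$. By Step~1, the dual basis of $G$ is represented by spheres $\alpha_i$ in $\Sigma^\circ$.

\step{Step 3: The embedding.}
It suffices to find, for each $i$, an embedding $E_i$ of the required form for which
\begin{equation}\label{eq:kill}
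(E_i)_*x=x-(x\cdot\Delta_i)\alpha_i,\qquad x\in G.
\end{equation}
Their composition then annihilates $G$. We drop the index.

Let $O\subset\inte Y^\circ$ be the open collar of $\Sigma^\circ$; it is an open subset of $\R^5$. Represent $\partial\Delta$ by a smoothly embedded sphere $\gamma\subset O$. A generic homotopy in $\inte Y^\circ$ from $\gamma$ to a small round sphere is an isotopy except for finitely many crossing changes. Each change takes place along an arc with its endpoints on the sphere. Since $\pi_1O\to\pi_1Y^\circ$ is onto, the arc can be isotoped into $O$.

Making the changes one at a time in $O$, we may assume that $\gamma$ bounds a smoothly embedded disc in $\inte Y^\circ$. This disc has the class of $\Delta$, because $H_3(A,\Sigma)\cong H_3(W,A^+)$ injects into $H_2(A^+)$. We call it $\Delta$ again.

Embed $\alpha$ in $O$, so close to $\Sigma$ that it misses $\Delta$. Join it to $\gamma$ by an arc $c\subset O$ compatible with the base paths. Let $R$ and $R_0\subset O\cap\inte R$ be regular neighborhoods of $\alpha\cup c\cup\Delta$ and $\alpha\cup c\cup\gamma$. Then $R\cong\bS^2\times D^3$, with core $\alpha$.

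The sphere $\gamma$ is unknotted in $R\setminus\alpha$. So $R\setminus\inte R_0$ is the boundary connected sum of a collar of $\partial R$ and a copy of $\bS^2\times D^3$, whose core is the meridian of $\gamma$. It therefore embeds in $R$, identically near $\partial R$, with the meridian going to $-\alpha$. Extend by the identity to an embedding $\iota\colon A\setminus\inte R_0\to A$. Let $E_i$ be the push of $A$ off the collar of $\Sigma$, followed by $\iota$.

A cycle $x$ off the collar is homologous in $A\setminus R_0$ to a cycle outside $R$ plus $x\cdot\Delta$ meridians. The meridian bounds in $A$, and \eqref{eq:kill} follows.
\end{proof}

\section{Proof of the Periodicity theorem}

We first find a copy of $S$ between $\Sigma$ and one of its iterated images. Let $M\supset A$ be the direct limit of $A\xrightarrow{E}A\xrightarrow{E}\cdots$. Then $E$ extends to a homeomorphism of the manifold $M$, and $M=\bigcup_jE^{-j}A$. By Proposition~\ref{prop:self}, $S_0\to M$ is a homotopy equivalence. In particular, $\inte M$ has a PL structure \cite{KS}.

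Let $O_1$ be the union of the part of $A$ below $S_0$ and a thin collar of the side of $A\setminus\Sigma$. It is a copy of $(0,1)\times S$. Let $O_2=M\setminus EA$. The pair $(M,O_1)$ is $j$-connected for all $j$. The pair $(M,O_2)$ is $2$-connected, because $(A,\Sigma)$ is. The two sets cover $M$ outside a compact subset of the interior.

We apply Stallings' argument \cite{St1}, as in \cite{Si1}. Engulf the $(n-3)$-skeleton of this compact part with $O_1$ and the dual $2$-skeleton with $O_2$, and stretch across the join structure. This gives a homeomorphism, compactly supported in $\inte M$, which takes $O_1$ to a set containing $EA$.

Shorten this copy of $(0,1)\times S$ slightly, move it into $A$ by a power of $E$, and replace $E$ by a higher power. We obtain a copy $B$ of $(0,1]\times S$ with bicollared frontier, for which
\[
EA\subset\inte_WB\subset B\subset A\setminus\Sigma.
\]
Its parametrization is the identity near the bottom and preserves the $S$-coordinate on the side.

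Let $R$ be the closure of $B\setminus EB$. Truncate $B$ and $EB$ at a low level. Then $EB$ is an external collar of $R$, so $R\cong R\cup EB=B\cong[0,1]\times S$. This identification respects the parametrization of the frontier of $B$, and that of its image under $E$. In the same way, the closure of $W\setminus B$ is a product compatibly with this parametrization.

The slab is the union of
\[
E^{N-2}B,\quad E^{N-3}R,\ \ldots,\ ER,\ R,\quad\overline{W\setminus B}.
\]
Map these $N$ regions onto consecutive unit slabs by first undoing the power of $E$ and then using one of the three product structures. This defines a homeomorphism $\Psi_N\colon[0,1]\times S\to[0,N]\times S$, which we may take to be a translation near the top and the bottom. After a change in a collar of the side, away from $\nu$, it equals $\psi_N$ on the boundary. Put $\theta_N=\psi_N^{-1}\Psi_N$.

Let $Q=A\setminus EA$. Define $u_N^{-1}$, up to locally constant terms, to be $v^{-i}$ on $J\cap E^iQ$ for $0\le i\le N-2$, to be $v^{1-N}$ on $J\cap E^{N-1}A$, and to be the identity elsewhere. The map $v$ moves only a compact part of $J$. By including a fixed radial homeomorphism in $\theta_N$, we may assume that $\nu$ has constant radius over this part. Then $u_N\times\id$ cancels the powers of $E$ in the definition of $\Psi_N$, up to a bounded exponent.

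Near the axis, $\Psi_N\circ(u_N\times\id)$ is therefore assembled from translates of finitely many maps, which meet in finitely many ways. This proves Theorem~\ref{thm:periodic}.\qed

\part{Knitting}\label{part:knitting}

\section{Statement of the Knitting theorem}

Let $Z$ be a compact contractible $(n-1)$-manifold with smooth interior. A \emph{thread} is a local embedding $h\colon I\times\inte Z\to\R^n$, where $I$ is an open interval. Its \emph{shapes} are its restrictions over unit subintervals, translated to $(0,1)$. A \emph{rethreading} is a homeomorphism
\[
e=\theta\circ(u\times\id)\colon I'\times Z\to I\times Z,
\]
where $\theta$ is compactly supported in the interior, and $u$ is increasing and is a translation near each end.

\begin{theorem}[Knitting theorem]\label{thm:knit}
Let $V$ be a relatively compact open subset of $\inte Z$, and let $g$ be a thread over $(-3,3)$ which is a local diffeomorphism. Then there is a $C^1$-solid family $\cU$ with the following property. If a thread $h$ over $(-3,3)$ agrees with $g$ up to a similarity over each of $(-3,-2)$ and $(2,3)$, then there is a rethreading $e$ for which the shapes of $he|I'\times V$ belong to $\cU$ modulo similarities. The rethreading is a translation over end intervals of fixed length.
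\end{theorem}

Thus the distortion in the middle of a thread can be traded for length.

Let $H=\partial Z$. By (T3) and (T4), the map $\bS^1\times Z\to\bS^1\times\bar cH$ which collapses an inner copy of $Z$ in each fiber is a limit of homeomorphisms agreeing with it near the boundary. We use the lift of one of them to identify $\R\times\inte Z$ with $T_1\subset X$. This identification commutes with integer translations. It preserves solidity, and it preserves the rethreadings whose end translations are integers.

\section{Stretching}

Let $q_s$, $s\in\R$, be inner products on $\R^n$. A map $g\colon T_r\to\R^n$ has \emph{$q$-shapes in $\cF$} if, for each $s$, its shape over $(s,s+1)$ belongs to $\cF$ after composition with an affine isometry $(\R^n,q_s)\to\R^n$.

\begin{lemma}[Stretching]\label{lem:stretch}
For each solid family $\cF$ of shapes on $T_r$, there are $r'>0$ and a solid family $\cF'$ of shapes on $T_{r'}$ such that, for each $L$, the following holds with some $\kappa>0$.

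Suppose that $g$ has $q$-shapes in $\cF$. Let $q'=q+\tau^2\ell^2$, where $\ell_s$ is a $q_s$-unit linear form and $\tau\colon\R\to[0,L]$ is supported in a compact interval. Suppose that $q$, $\ell$ and $\tau$ vary at a rate at most $\kappa$, measured in $q_s$. Then there is a rethreading $e=\theta\circ(u\times\id)$ for which $ge$ has $(q'\circ u)$-shapes in $\cF'$.

Here $u$ is $1$-Lipschitz, $\theta$ is supported in $T_r$ and changes $t$ by at most $5$, and $e$ is a translation beyond distance $5$ from the interval.
\end{lemma}

The point is that $\cF'$ does not depend on $L$.

\begin{proof}
Put $a=(1+\tau^2)^{1/2}$ and $D_a=\operatorname{diag}(a,1,\ldots,1)$. Solidity is preserved by composition with maps which are $2$-bilipschitz on balls of a fixed radius. We decrease $r$ freely.

\step{Step 1: Reduction to constant $q$ and $\ell$.}
Choose slowly varying linear isometries $A_s\colon(\R^n,q_s)\to\R^n$ with first component $\ell_s$. Choose vectors $b_j$ so that $A_jg+b_j$ and $A_{j+1}g+b_{j+1}$ agree at the point $(j,0)$. Glue these maps by a partition of unity which is uniformly Lipschitz in the charts $A_sg$. The result $\tilde g$ is locally $A_sg$ followed by a map whose derivative is within $C\kappa$ of the identity. This map is $2$-bilipschitz even after conjugation by $D_a$, if $\kappa$ is small in terms of $L$.

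So we may replace $g$ by $\tilde g$, and assume that $q$ is Euclidean and $\ell=x_1$. After multiplying $g$ by a constant, we may also assume that each point of $T_{r/2}$ has a small neighborhood which is mapped homeomorphically onto the ball of radius $10$ about its image.

\step{Step 2: Insertion of periods.}
Divide the axis into equal short intervals, called \emph{blocks}, near each of which $g$ is injective. By Lemma~\ref{lem:patch}(1) we may assume that $g$ has finitely many shapes modulo $\Z^n$ over the relevant interval. After one translation, no endpoint of a block is mapped into a hyperplane $x_1\in\Z$.

For each block and each such hyperplane, cover their intersection by the interior of a compact smooth $(n-1)$-manifold in the hyperplane. Take it inside the image of a thin tube over the open block. Thicken these manifolds to slabs of a small common width $2\eta$. Then the sides of the slabs miss the axis, and the axis meets $\{\operatorname{dist}(x_1,\Z)\le\eta\}$ only in the slabs. The preimages of the slabs in $X$ are disjoint. Only finitely many configurations occur.

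Let $\zeta\colon\R\to\R$ be smooth, nondecreasing, and locally constant off $\Z+(-\eta,\eta)$, with $\zeta(0)=0$ and $\zeta(x+1)=\zeta(x)+1$. Let $\omega_a$ act on $\R^n$ by $x_1\mapsto x_1+(a-1)\zeta(x_1)$. Let $a_j$ be the value of $a$ at the center of the $j$th block.

When $a_j>1$, apply Theorem~\ref{thm:periodic} to each component of the slabs of this block, with $N$ comparable to $a_j$. Off the slabs, $\omega_{a_j}$ is locally a translation near the axis. We obtain a rethreading $e_0$ such that $\omega_{a_j}ge_0$ is solid modulo translations on a thin tube over the lengthened $j$th block, and slightly beyond its ends. The bounds depend only on $\cF$.

\step{Step 3: From $\omega_a$ to $D_a$.}
The diffeomorphisms $\chi_a=D_a^{-1}\omega_a$ fix the hyperplanes $x_1\in\Z$. Let $\xi_s$ be the time-dependent vector field which generates $s\mapsto\chi_{\exp s}$. Choose $b\colon T_r\to[0,\infty)$, compactly supported and Lipschitz in the charts $g$. On the neighborhoods from Step~1 we require that $b$ be $C\kappa$-Lipschitz and within $C\kappa$ of $\log a$. Let $\chi$ be the time-one map on $T_r$ of the field $b(x)\xi_{sb(x)}(x)$, read in these charts.

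Near the $j$th block, the derivatives of $\chi$ and $\chi_{a_j}$ differ by at most $C(\cF,L)\kappa$. Hence $D_{a_j}g\chi e_0$ is locally $\omega_{a_j}ge_0$ followed by $D_{a_j}\chi\chi_{a_j}^{-1}D_{a_j}^{-1}$. The latter map is $2$-bilipschitz for small $\kappa$. Take $e=\chi e_0$.
\end{proof}

\section{Proof of the Knitting theorem}

We call a bound \emph{universal} if it does not depend on $h$.

\step{Step 1: Long ends.}
Let $p$ be the point $t=5/2$ of the axis. The space $X$ is a cone with vertex $p$. By Lemma~\ref{lem:dilation} and (T2), after a fixed modification near $p$, the map $g$ conjugates a dilation about $p$ to a Euclidean dilation. Move $p$ to $t=0$, and let $u$ solve
\[
u'=\min\{1,\max\{10|u|,\delta\}\}.
\]
The map $(s,y)\mapsto(u(s),u'(s)y)$ on $T_{1/2}$ extends to a rethreading. It produces shapes which are solid modulo similarities, uniformly in $\delta$, and a length which tends to infinity as $\delta\to0$. Do the same at $t=-5/2$, and apply Lemma~\ref{lem:patch}(2) to the ends and, once and for all, to the middle.

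We may thus assume that $h$ is a local diffeomorphism on $T_{1/4}$. It consists of a fixed middle part and two ends. The ends are universally $C^1$-solid modulo similarities, and are as long as we wish.

\step{Step 2: Subdivision.}
The open contractible manifold $\inte Z$ immerses in $\R^{n-1}$. Let $h_0$ be the product of such an immersion and $\id_\R$. Fix an interval $I_0$ containing the middle part with a wide margin. Given a large number $N$, let $\tau$ equal $N$ on $I_0$ and decrease to zero within the ends. Since the ends are long, the decrease can be as slow as we need in terms of $N$.

Apply Lemma~\ref{lem:stretch} to $h_0$ a total of $n$ times, with $\ell=x_1,\ldots,x_n$. The reparametrizations are $1$-Lipschitz, so they do not increase the rates of variation. We obtain a rethreading $e_1$ for which $h_0e_1$ has universally solid $q$-shapes, where $q=(1+\tau^2)|x|^2$. Over the ends of Step~1, $hh_0^{-1}$ is universally $C^1$-solid modulo similarities. So the shapes of $he_1$ are universally solid there, modulo similarities.

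\step{Step 3: Removal of the distortion.}
Let $A$ be the derivative of $hh_0^{-1}$ divided by its least singular value, and let $\ell_1,\ldots,\ell_n$ be its rows. Then $|A|$ has a bound independent of $N$, and a universal bound on the ends. Let $\varphi$ be a cutoff which equals $1$ near the middle part and is supported well inside $I_0$.

Over $I_0$ the shapes of $h_0e_1$ have diameter $O(1/N)$. Hence $A$ and $\varphi$, evaluated at $e_1(s,0)$ for integers $s$ and interpolated, vary arbitrarily slowly when $N$ is large. So we may apply Lemma~\ref{lem:stretch} another $n$ times, with $L$ independent of $N$, to add the forms $(1+N^2)\varphi^2\ell_i^2$ to $q$ one by one. We obtain $e_2$ such that $h_0e_1e_2$ has universally solid $q'$-shapes, where over $I_0$
\[
q'(x)=(1+N^2)\bigl(|x|^2+\varphi^2|Ax|^2\bigr).
\]
This form is universally comparable to $(1+N^2)|Ax|^2$. For large $N$, the derivative of $hh_0^{-1}$ is nearly constant on each of these shapes. Hence the shapes of $he_1e_2$ are universally solid modulo similarities, on a tube $T_r$ of universal radius.

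\step{Step 4: Conclusion.}
Precompose with a radial homeomorphism which moves a neighborhood of $\R\times\overline V$ into $T_r$. Let it taper to the identity in the unchanged outer parts of the thread. There we also adjust the end translations to integers. Finally apply Lemma~\ref{lem:patch}(2) relative to the ends. These operations have universal bounds.\qed

\part{Evolution}\label{part:evolution}

\section{Evolution of tubes}

Let $k\ge1$, $m\ge4$ and $n=k+m$. In this part $H$ is a homology $(m-1)$-sphere. By (T3) it bounds a contractible manifold $C\subset\R^m$ with bicollared boundary and $0\in\inte C$. Let $C\subset C_1\subset C_2$ be obtained by adding collars. Let $F=C_2\cup D$, where $D\cong D^{m-1}\times[0,1]$ is a ball attached along one end. By (T2) we may take the outer half of $D$ to be a round cylinder. Let $F^+$ be an open collar neighborhood of $F$.

We use two embeddings of $F^+$ into a compact part of $\inte C$. The first, $\sigma$, is multiplication by a small constant. The second, $\beta$, is a push along a collar. Thus there is a homeomorphism
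\[
b\colon H\times[0,1]\to C\setminus\inte\beta C,\qquad b(z,1)=z,\quad b(z,0)=\beta(z).
\]
By (T2) we may assume that $\beta=\sigma$ near $D$. We also write $\beta$ and $\sigma$ for their products with $\id_{\R^k}$.

A \emph{tube} is a pair $(h,\rho)$, where $h\colon\R^k\times\inte C_1\to\R^n$ is an embedding and $\rho\colon\R^k\to(0,1]$ is $1$-Lipschitz. Its \emph{shapes} are the maps
\[
(t,y)\mapsto h(t_0+\rho(t_0)t,y),\qquad|t|<\tfrac12,
\]
taken modulo similarities. A homeomorphism of $\R^k\times C$ is \emph{bounded} if its conjugates by these rescalings lie in a given solid family, and if it is supported in $\R^k\times K$ for a given compact set $K\subset\inte C$.

\begin{theorem}[Evolution theorem]\label{thm:evolution}
There is a $C^1$-solid family $\cU$ with the following property. Let $(h,\rho)$ be a tube with shapes in a $C^1$-solid family $\cF$. Then there is a tube $(h',\rho')$ with shapes in $\cU$ for which
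\[
h'=h\circ\Theta\circ\beta\qquad\text{and}\qquad c\rho\le\rho'\le\rho/10.
\]
Here $\Theta$ is a bounded homeomorphism which changes $t$ by at most $\rho(t)/100$. The constant $c>0$ and the bounds for $\Theta$ depend only on $\cF$.
\end{theorem}

Fix a triangulation $\mathcal T$ of $\R^k$ whose simplices have size comparable to a small multiple of $\rho$, and whose stars fall into finitely many similarity classes. It is obtained by subdividing suitable dyadic cubes. Let $t_j$ be the barycenters of its $k$-simplices. For small $\eta>0$ put $r_j=\eta\rho(t_j)$ and
\[
\cN=(\R^k\times D)\cup\Bigl(\bigl(\R^k\setminus\textstyle\bigcup_jB(t_j,r_j)\bigr)\times F\Bigr).
\]
The first lemma says that $\cN$ is tame.

\begin{lemma}[Compression]\label{lem:compress}
There is a bounded homeomorphism $\theta_1$ for which $\theta_1\beta=\sigma$ on a uniform neighborhood of $\cN$. It changes $t$ by a bounded multiple of the size of the nearby simplices. Its other bounds depend on $\eta$.
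\end{lemma}
\begin{proof}
Let $K_i=(\R^k\times D)\cup(\mathcal T^{(i)}\times F)$ for $-1\le i<k$. We claim that, for $i\ge0$, a homeomorphism of $\R^k\times F^+$ moves $K_i$ into any given uniform neighborhood $O$ of $K_{i-1}$.

Let $\tau$ be an $i$-simplex and $B$ a small normal ball of $\tau$. Thicken $C_2$ slightly, away from $D$, to a manifold $C_2'$. Since $\dim B=k-i\ge1$, the product $B\times C_2'$ is a ball by (T3). The set $\{0\}\times C_2$ meets its boundary only in the flat disc $B\times(C_2\cap D)$. So an isotopy fixed on the boundary moves this set arbitrarily close to the disc. Apply the isotopy over $\tau$, and let it taper off so close to $\partial\tau$ that the tapering takes place in $O$. The supports for different simplices are disjoint, and only finitely many configurations occur. This proves the claim, with uniform bounds.

By composition we obtain a homeomorphism $\gamma$ which moves a uniform neighborhood of $K_{k-1}$ into the set where $\beta=\sigma$. Conjugate it by a homeomorphism of $\R^k$ which preserves the simplices and contracts them towards the points $t_j$. Then the same holds for $\cN$. Extend $\beta\gamma\beta^{-1}$ and $\sigma\gamma\sigma^{-1}$ by the identity, and put $\theta_1=(\sigma\gamma\sigma^{-1})^{-1}(\beta\gamma\beta^{-1})$.
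\end{proof}

\begin{lemma}[Twisting]\label{lem:twist}
If $\eta$ is small in terms of $\cF$, there is a bounded homeomorphism $\theta_2$ with the following properties. It changes $t$ by an arbitrarily small multiple of $\rho$. The shapes of $h\theta_2\sigma$ at scale $\eta\rho$ lie in a $C^1$-solid family independent of $\cF$. On $B(t_j,20r_j)\times F^+$, the map $h\theta_2\sigma$ is a similarity in the variables $((t-t_j)/r_j,y)$.
\end{lemma}
\begin{proof}
After a mollification near $\R^k\times\{0\}$, the shapes of $h$ have bounded derivatives of all orders there. Let $\tilde\rho$ be a regularization of $\rho$. Put $\phi=h(\cdot,0)$, and let $\lambda$ be the Hilbert--Schmidt norm of $d\phi$. The derivatives $\partial h/\partial y_i$ determine an orthonormal normal frame $\nu_1,\ldots,\nu_m$. Choose functions $\chi_l$ of $\log\tilde\rho$, supported where $\tilde\rho\approx2^{-l}$, such that $\sum\chi_l^2=1$ and the supports for indices of equal parity are disjoint.

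Fix a coordinate $t_i$ and a parity. Following Nash \cite{Na}, replace $\phi$ by
\[
\phi+\sum_l\frac{\lambda\chi_l}{\mu2^l}\bigl(\cos(\mu2^lt_i)\,\nu_1+\sin(\mu2^lt_i)\,\nu_2\bigr),
\]
the sum being over this parity. For large $\mu$ this is the graph of a small normal section, so the replacement is induced by a bounded diffeomorphism. It increases the induced metric by $\lambda^2\sum_l\chi_l^2\,dt_i^2+O(\lambda^2/\mu)$. Perform the $2k$ twists in succession, keeping $\lambda$ fixed and choosing each $\mu$ large. At the end the induced metric lies between $\frac12\lambda^2|dt|^2$ and $3\lambda^2|dt|^2$.

By the uniqueness of tubular neighborhoods, a further bounded diffeomorphism gives
\[
h\theta_2\sigma(t,y)=\phi(t)+\eta\lambda(t)\tilde\rho(t)\textstyle\sum_iy_i\nu_i(t),
\]
where $\phi$ and $\nu_i$ are the final map and frame. At scale $\eta\rho$, the normalized shapes differ by $O(\eta)$ in $C^2$ from linear maps of universally bounded dilatation. Near $t_j$ we remove the error by a cutoff. We then correct the linear part by a diffeomorphism of the target, taken from a fixed compact family and supported in a ball of radius $C\lambda(t_j)r_j$. For small $\eta$ this ball lies in the tube and meets only the nearby sheet of $\phi$.
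\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:evolution}]
Let $\hat h=h\theta_2\theta_1\beta$, defined on $\R^k\times F^+$. On $\cN$ it equals $h\theta_2\sigma$, so it has the required shapes outside the balls $B(t_j,r_j)$. We normalize so that $t_j=0$, $r_j=1$, and $\hat h$ is the inclusion near $\cN\cap\{|t|<20\}$. By Lemma~\ref{lem:finite} we may assume that $\hat h$ is one of finitely many maps near $\{|t|\le10\}\times F$. So any modification of it which is compactly supported there is automatically bounded.

Choose a smooth function $\zeta\ge0$ on $F$ which vanishes off the round cylinder in $D$. On the cylinder it depends only on the height, has positive derivative where it is positive, and reaches a value above $4^3$. Let
\[
Z_s=\{(t,y)\in\R^k\times F:|t|^2+\zeta(y)=4^s\},\qquad|s|\le3.
\]
The manifold $Z=Z_0$ is the product of $\bS^{k-1}$ and a contractible manifold, with a $k$-handle attached along $\bS^{k-1}\times\{\text{point}\}$. Hence it is contractible. Its interior is smooth. A gradient-like flow gives an embedding $g\colon[-3,3]\times Z\to\R^k\times F$, smooth in the interior, with $g(\{s\}\times Z)=Z_s$ and
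\[
g(s,\omega,y)=(2^s\omega,y)\qquad\text{for }\omega\in\bS^{k-1},\ y\in C_2.
\]

Over $(2,3)$ the image of $g$ lies in $\cN$, so $\hat hg=g$ there. The set $\{|t|^2+\zeta\le4^{-2}\}$ is a ball by (T3). By (T2), after a modification supported near this ball, $\hat h$ is a similarity on it. Thus Theorem~\ref{thm:knit} applies to the thread $\hat hg$, with $V\supset\bS^{k-1}\times C_1$. It gives a rethreading $e=\theta\circ(u\times\id)$, where $u\colon(-\ell_j,3)\to(-3,3)$ is the identity near $3$.

Extend $u$ to $\R$ by translations, and put $w(2^s\omega)=2^{u(s)}\omega$. This homeomorphism of $\R^k$ is a dilation near the origin and the identity for $|t|\ge8$. The map $w\times\id$ on $\R^k\times C_1$ extends, by tapering across a collar, to a homeomorphism supported in $\{|t|\le8\}\times C_2$. Define
\[
h'=\hat h\circ(g\theta g^{-1})\circ(w\times\id).
\]
Then $h'(2^s\omega,y)=\hat hge(s,\omega,y)$ for $-\ell_j<s<3$. For $|t|\le2^{-\ell_j}$, the map $h'$ is a similarity in the variables $(2^{\ell_j}t,y)$.

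Do this for every $j$ and return to the original coordinates. Since $(s,\omega)\mapsto2^s\omega$ is conformal, the shapes of $h'$ at the scale
\[
\rho'(t)=\min\Bigl\{\eta\rho(t),\ \inf_j\max\{|t-t_j|,2^{-\ell_j}r_j\}\Bigr\}
\]
lie in a $C^1$-solid family determined by Lemma~\ref{lem:twist} and Theorem~\ref{thm:knit}. This family does not depend on $\cF$. Only finitely many lengths $\ell_j$ occur, so $\rho'\ge c\rho$. All modifications combine to a bounded homeomorphism $\Theta$. It changes $t$ by at most $\rho/100$ if $\mathcal T$ is fine enough.
\end{proof}

\section{Proof of the Quasisymmetric triangulation theorem}

Call an embedding $f$ of $\{r<r_0\}\subset\R^k\times cL$ in $\R^n$ \emph{solid at the axis} if the maps $x\mapsto f((t,0)+sx)$ on the unit ball, for $t\in\R^k$ and all small $s>0$, form a solid family modulo similarities.

\begin{proposition}\label{prop:limit}
There is an embedding of $\{r<1\}\subset\R^k\times cH$ in $\R^n$ which is solid at the axis.
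\end{proposition}
\begin{proof}
Let $h_0$ be the inclusion and $\rho_0=1$. Add its shape to $\cU$, and apply Theorem~\ref{thm:evolution} repeatedly with $\cF=\cU$. We obtain tubes $(h_i,\rho_i)$ with $h_{i+1}=h_i\Theta_i\beta$, and all bounds are independent of $i$. For $z\in H$ and $\rho_{i+1}(t)\le r\le\rho_i(t)$ put
\[
f(t,r,z)=h_i\Theta_i\Bigl(t,\ b\Bigl(z,\frac{r-\rho_{i+1}(t)}{\rho_i(t)-\rho_{i+1}(t)}\Bigr)\Bigr).
\]
This is an embedding off the axis. For $r\le\rho_i(t)$, the point $h_i^{-1}f(t,r,z)$ lies in $\bar B(t,\rho_i(t)/50)\times C$.

Let $Q_i(t)=h_i(\bar B(t,\rho_i(t)/4)\times C)$. For a fixed compact set $K\subset\inte C$,
\[
Q_{i+1}(t)\subset h_i(\bar B(t,\rho_i(t)/8)\times K).
\]
By solidity, $Q_{i+1}(t)$ is at distance at least $c\diam Q_i(t)$ from the complement of $Q_i(t)$. The volume of $Q_i(t)$ is comparable to $(\diam Q_i(t))^n$, and a definite fraction of it lies outside $Q_{i+1}(t)$. So the diameters decay geometrically, while consecutive ones are comparable. Let $f(t,0)$ be the point of $\bigcap_iQ_i(t)$.

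Consider two points $x,x'$ within distance $\rho_i(t_0)/20$ of $(t_0,0)$. Measure distances in the units $\rho_i(t_0)$ and $\diam Q_i(t_0)$. For each fixed $l$, the map $f$ is uniformly solid on $\{r\ge\rho_{i+l+3}\}$, since only a bounded number of stages enter there. So suppose that $x=(t,r,z)$ has $r\le\rho_{i+l+2}(t)$. Then $f(x)\in Q_{i+l+1}(t)$.

If $x'$ is close to $x$, in terms of $l$, then $f(x')\in Q_{i+l}(t)$. This set is small for large $l$, which gives equicontinuity. If $|x-x'|\ge\varepsilon$ and $l$ is large in terms of $\varepsilon$, then $f(x')\notin Q_{i+l}(t)$. Hence $|f(x)-f(x')|\ge c(\varepsilon)$. Finally, every small scale is comparable to some $\rho_i(t_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A point in an open $k$-simplex has a neighborhood bilipschitz equivalent to a neighborhood of the origin in $X=\R^k\times cL$. Here $X$ is a manifold, and the link $L$ is a polyhedral homology manifold with the homology of $\bS^{n-k-1}$. If $n-k\le3$, then $L$ is a PL sphere. By Perelman's theorem the same holds for $n=4$ and $k=0$. So let $n\ge5$ and $n-k\ge4$. By downward induction on $k$, we may assume that $X$ has quasisymmetric charts off the axis $\R^k$.

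\step{Step 1: An embedding solid at the axis.}
For $k=0$ this is given by Lemma~\ref{lem:dilation}. Let $k\ge1$. By (T4) there is a cell-like map $H\to L$ from a manifold, which is then a homology sphere. Let $M$ be a closed hyperbolic $(k+1)$-manifold. Then $M\times L$ is a manifold, and $M\times H\to M\times L$ is approximated by a homeomorphism. Lift its inverse to
\[
\mathbb H^{k+1}\times L\to\mathbb H^{k+1}\times H,\qquad\mathbb H^{k+1}=\R^k\times(0,\infty).
\]
The lift and its inverse are uniformly continuous, and they move the first coordinate a bounded hyperbolic distance. So the lift extends by the identity on the axis to a homeomorphism $X\to\R^k\times cH$, whose conjugates by translations and dilations form a solid family. Compose it with the map of Proposition~\ref{prop:limit}, and call the result $f$.

\step{Step 2: Quasisymmetry.}
The shapes of $f$ on the small Whitney pieces $Q_i\times L$ are solid modulo similarities. Apply Lemma~\ref{lem:patch}(3). The modified map, again called $f$, is still solid at the axis. It has finitely many Whitney shapes, all locally quasisymmetric. Hence, for some $c>0$, it is uniformly quasisymmetric on the balls $B(x,c\,r(x))$ near the axis.

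Let $x,a,a'$ be near the origin, with $|x-a|\le|x-a'|=d$. We claim that
\[
|f(x)-f(a)|\le C|f(x)-f(a')|.
\]
If $d<c\,r(x)$, this has just been shown. Otherwise the three points lie in a ball of radius $Cd$ centered on the axis, and the claim follows from solidity. An embedding of a connected doubling space in $\R^n$ with this property is quasisymmetric \cite[Theorem 10.19]{He1}. This proves (1).

\step{Step 3: The global statement.}
The charts in (1) make $P$ a quasiconformal manifold. The same holds for the other polyhedron or Riemannian manifold. By (T6) there is a locally quasiconformal homeomorphism between them. It is locally quasisymmetric in the given metrics, and hence quasisymmetric by compactness \cite{TV1}.
\end{proof}

Theorem~\ref{thm:sphere} is a special case of part (2).

\part{Applications}

\section{Quasiregular maps with small branch sets}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
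Let $\varphi$ and $\varphi'$ be quasisymmetric, and orient them so that $F=\varphi'f\varphi^{-1}$ is sense-preserving. The map $f$ is injective on each simplex. So $|f(x')-f(x)|$ is uniformly comparable to $|x'-x|$ whenever $x'$ is close enough to $x$. By quasisymmetry, the linear dilatation
\[
\limsup_{r\to0}\frac{\max_{|x'-x|=r}|F(x')-F(x)|}{\min_{|x'-x|=r}|F(x')-F(x)|}
\]
is bounded on $\bS^n$. A sense-preserving, discrete and open map with this property is quasiregular \cite[Section II.6]{Ri}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Let the binary icosahedral group $G$ act on $\R^{n+1}=\R^{n-3}\times\R^4$, trivially on the first factor and by quaternion multiplication on the second. Let $P$ be the boundary of an invariant convex polytope about the origin. Subdivide it so that $f\colon P\to P/G$ is simplicial. The quotient is the $(n-3)$-fold suspension of the Poincar\'e sphere, so it is homeomorphic to $\bS^n$.

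The map $f$ has degree $120$, and it branches exactly on $P\cap(\R^{n-3}\times\{0\})$. In the preceding proof we may take $\varphi$ to be the radial projection, which is bilipschitz. Then the branch set of $\varphi'f\varphi^{-1}$ is the round sphere $\bS^n\cap(\R^{n-3}\times\{0\})$.
\end{proof}

\end{document}
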